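\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Averaged Wick squares and the dynamical critical\\ exponent of Kawasaki dynamics in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
This article estimates the cumulants of the Ising model at fixed magnetization in inhomogeneous external fields and applies the estimates to Kawasaki dynamics. For the nearest-neighbour model in a box of side length $L$ in dimension $d\geq 9$, with free boundary condition and zero magnetization, the relaxation time is shown to be of order $L^2/(\beta_c-\beta+L^{-2})$ uniformly in $\beta\leq\beta_c$. At the critical point it is of order $L^4$, which confirms the predicted dynamical exponent $z=4$. In dimensions seven and eight the same estimate is proved outside a window around the critical point.
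\end{abstract}

\section{Introduction}

This article has two parts. The first one (Section~\ref{sec:cumulants}) concerns the Ising model in equilibrium under a conservation law. To be precise, let $d\geq 7$ and $L\geq 2$ be integers, let $\Lambda=\{1,\dots,L\}^d$ and $N=L^d$, let $\beta_c$ be the critical inverse temperature of the nearest-neighbour Ising model on $\Z^d$, and let $\beta\in[0,\beta_c]$. For a field $h\in\R^\Lambda$ and a value $m$ of the magnetization $M(\sigma)=\sum_{x\in\Lambda}\sigma_x$ consider the probability measure
\begin{equation}\label{eq:canonical}
\nu_{\beta,h,m}(\sigma)\;\propto\;1_{\{M(\sigma)=m\}}\,
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\;x\sim y}\sigma_x\sigma_y+\sum_{x\in\Lambda}h_x\sigma_x\Big)
\end{equation}
on $\{-1,1\}^\Lambda$. Without the constraint $M=m$, the covariances of the spins are nonnegative, and by an inequality of Ding, Song \& Sun~\cite{DSS} they are largest for $h=0$. With the constraint, every row of the covariance matrix sums to zero and these correlation inequalities are no longer available. We get around this by Fourier inversion in the chemical potential, which leads to complex fields. Proposition~\ref{prop:tree} bounds the third cumulant by a tree diagram for fields with arbitrary real part and small constant imaginary part. Proposition~\ref{prop:canonical} deduces bounds for the second and third cumulants of \eqref{eq:canonical}. They are expressed through the quantity
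\begin{equation}\label{eq:Xi}
\Xi=\Xi_L(\beta):=\frac{1}{\beta_c-\beta+L^{-2}},
\end{equation}
which is the order of the susceptibility in $\Lambda$, and they hold under the condition
\begin{equation}\label{eq:condition}
\Xi_L(\beta)^4\leq L^{d-1}.
\end{equation}
Since $\Xi\leq L^2$, condition \eqref{eq:condition} is always satisfied if $d\geq 9$. An overview of the estimates is given in Subsection~\ref{sec:summary}.

In the second part (Section~\ref{sec:dynamics}) these estimates are applied to Kawasaki dynamics~\cite{Kawasaki}, in which neighbouring spins are exchanged. Let $\omega\in\{-1,0,1\}^{\Z^d\setminus\Lambda}$ be a boundary condition ($\omega=0$ is the free one), put $\eta_x=\beta\sum_{y\notin\Lambda,\,y\sim x}\omega_y$, and let $\nu=\nu_{\beta,\eta,m}$. Write $\sigma^{xy}$ for $\sigma$ with the spins at $x$ and $y$ exchanged and $\nabla_{xy}F(\sigma)=F(\sigma^{xy})-F(\sigma)$. The Dirichlet form and the relaxation time are
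\begin{equation}\label{eq:trel}
\mathcal{E}(F)=\frac12\sum_{\{x,y\}\subset\Lambda,\;x\sim y}\nu\big[(\nabla_{xy}F)^2\big],
\qquad
\trel=\sup_{F\text{ nonconstant}}\frac{\Var_\nu(F)}{\mathcal{E}(F)} .
\end{equation}
For all reversible exchange rates that are bounded above and below, such as the Metropolis or heat-bath rates, the inverse spectral gap equals $\trel$ up to constant factors. The dynamics is the basic example of ``Model B'' in Hohenberg \& Halperin~\cite{HH}. The prediction is that $\trel$ grows like $L^z$ at the critical point, where $z$ is four minus the anomalous dimension of the spin field. Above four dimensions this means $z=4$. We now describe what was known.

\emph{In the case $\beta<\beta_c$}, Lu \& Yau~\cite{LuYau} and Cancrini \& Martinelli~\cite{CM} proved that $\trel$ is of order $L^2$ under strong mixing assumptions. Strong spatial mixing throughout this range was established in~\cite{DSS}. These results do not identify how the constant in front of $L^2$ diverges as $\beta\uparrow\beta_c$. Spohn \& Yau~\cite{SY} showed that the bulk diffusion coefficient is comparable to the inverse susceptibility. This suggests $\trel\asymp L^2\Xi$, but it does not bound the spectral gap from below. On other graphs, fast relaxation at fixed magnetization was proved by Bauerschmidt, Bodineau \& Dagallier~\cite{BBDk} under a spectral condition and by Kuchukova, Pappik, Perkins \& Yap~\cite{KPPY} below the uniqueness threshold of the regular tree. Neither condition reaches the critical point of $\Z^d$.

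\emph{In the case $\beta=\beta_c$}, the earlier upper bounds that we know of concern the nonconservative Glauber dynamics. Lubetzky \& Sly~\cite{LS} proved a polynomial bound for $d=2$, and Bauerschmidt \& Dagallier~\cite{BD} proved one for $d\geq5$. The exponents in these bounds are not sharp. Sharp exponents were obtained for hierarchical models by Bauerschmidt \& Bodineau~\cite{BB}. We are not aware of a published polynomial upper bound for critical Kawasaki dynamics on $\Z^d$.

Our first main result, Theorem~\ref{thm:upper} in Subsection~\ref{sec:upper}, states that
\[
\trel\leq C\,L^2\,\Xi_L(\beta)
\]
under \eqref{eq:condition}, for all boundary conditions and all magnetization densities in a compact subset of $(-1,1)$. The second main result, Theorem~\ref{thm:sharp} in Subsection~\ref{sec:sharp}, shows that this bound is attained at zero magnetization with free boundary condition. In particular,
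\[
c\,L^4\leq\trel\leq C\,L^4\qquad\text{for }\beta=\beta_c\text{ and }d\geq9 .
\]
The prediction $z=4$ is thus proved for the nearest-neighbour model in all dimensions $d\geq9$. For $d\in\{7,8\}$ we obtain the sharp order $L^2/(\beta_c-\beta)$ as soon as $L\geq(\beta_c-\beta)^{-4/(d-1)}$, but we do not reach $\beta_c$. Dimensions five and six are not covered.

The strategy has a parallel in E, Jentzen \& Shen~\cite{EJS}. They observed that a Wick power which diverges at a fixed time may be finite after integration in time, and that the question is decided by a second moment which reduces to a discrete convolution. For the Wick square the integration gains two dimensions and moves the threshold to $d=6$. A similar mechanism appears here at large scales instead of small ones. Our time variable is that of Eldan's stochastic localization~\cite{Eldan}, which lowers the inverse temperature at the price of a random field; see \cite{EKZ,CE} for Ising models and \cite{BBDs} for the equivalent Polchinski flow. Bounding the covariance at each fixed time, as in~\cite{BD}, loses a power of $\Xi$. We estimate instead the second moment of its time-ordered exponential. The error is controlled by the variance of a Wick square (Lemma~\ref{lem:wick}). The bound on this variance diverges at the critical point if $d\leq8$, but its time integral converges if $d>6$ (Lemma~\ref{lem:flow}). The stronger restriction $d\geq9$ comes from the conservation law.

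Several further ideas have earlier sources. The linearized localization flow appears in Mikulincer \& Shenfeld~\cite{MS} and Klartag \& Lehec~\cite{KL}. The induction in Proposition~\ref{prop:tree} is a variant of Weitz's recursion~\cite{Weitz}; for its use with complex parameters see, e.g.,~\cite{LSS}. A tree bound for the fourth cumulant in zero field is due to Aizenman~\cite{Aizenman}. The route from a zero-free region through a local limit theorem to covariance bounds at fixed particle number was taken by Jain, Michelen, Pham \& Vuong~\cite{JMPV} and in~\cite{KPPY}. The new points are that the tree bound holds in arbitrary fields up to the critical point, and that it survives the conditioning in a norm strong enough for the time integration.

\subsection{Notation}

We fix $\rho\in(0,1)$. An integer $m$ is called \emph{admissible} if $m-N$ is even and $|m|\leq(1-\rho)N$. The letters $c$, $C$ and $L_0$ denote positive constants that may change from line to line and depend only on $d$ and $\rho$. In Subsection~\ref{sec:fixed} they may also depend on a parameter $r$, which is later chosen as a function of $d$. The symbol $O(\cdot)$ refers to such constants.

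For $u,v\in\C^\Lambda$ we write $u\cdot v=\sum_xu_xv_x$, without complex conjugation, and $|v|$ for the Euclidean norm. The constant vector is $\one$ and the coordinate vectors are $e_x$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Inequalities between vectors or matrices are meant entrywise, and $Q$ is the adjacency matrix of $\Lambda$. For a symmetric tensor $U$ of order three, $U[v]$ is the matrix with entries $\sum_xv_xU(x,y,z)$. We often use that the operator norm of a nonnegative symmetric matrix is at most its largest row sum.

\section{Cumulants of the Ising model at fixed magnetization}\label{sec:cumulants}

\subsection{Setting and assumptions}\label{sec:setting}

In all of Section~\ref{sec:cumulants} we have $d\geq7$, $L\geq2$ and $\beta\in[0,\beta_c]$, and we put $J=\beta Q$. For $D\subset\Lambda$ and $g\in\C^\Lambda$ let
\[
Z^D(g)=\sum_{\sigma\in\{-1,1\}^D}\exp\Big(\frac12\sum_{x,y\in D}J_{xy}\sigma_x\sigma_y+\sum_{x\in D}g_x\sigma_x\Big).
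\]
If $Z^D(g)\neq0$, then $\langle\cdot\rangle^D_g$ denotes the associated normalized, possibly complex, expectation. Its first three cumulants are
\[
p^D_g(x)=\partial_{g_x}\log Z^D(g),\qquad A^D_g(x,y)=\partial_{g_y}p^D_g(x),\qquad U^D_g(x,y,z)=\partial_{g_z}A^D_g(x,y).
\]
They are indexed by $\Lambda$ and vanish if an index lies outside $D$. The superscript is dropped if $D=\Lambda$. For $h\in\R^\Lambda$ and $\theta\in\R$ the subscript ``$h,\theta$'' stands for the field $h+\ii\theta\one$. Finally, $S(x,y)=\langle\sigma_x\sigma_y\rangle_0$ is the two-point function in $\Lambda$ in zero field. We use the following published results.

\begin{itemize}
\item[(F1)] By the Griffiths inequalities (see, e.g., \cite{FV}), $S(x,y)$ is nondecreasing in the domain, $S(x,y)\geq S(x,u)S(u,y)$, and $S(x,u)\geq\tanh\beta$ for $x\sim u$.
\item[(F2)] For all $D\subset\Lambda$ and $h\in\R^\Lambda$ we have $0\leq A^D_h\leq S$. This follows from the FKG inequality, Corollary~1.3 in~\cite{DSS}, and (F1).
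\item[(F3)] We have $S(x,y)\leq C(1+|x-y|)^{2-d}$ by the infrared bound (see \cite{FSS} and Section~5 in~\cite{ADC}). For $\beta<\beta_c$ we have $\sum_yS(x,y)\leq C/(\beta_c-\beta)$; see \cite{Aizenman,AG}.
\item[(F4)] Lebowitz's inequality~\cite{Lebowitz} gives $\partial_\beta S\leq SQS$.
\item[(F5)] At $\beta=\beta_c$ we have $\sum_{x,y\in\Lambda}S(x,y)\geq cL^{d+2}$. Camia, Jiang \& Newman~\cite{CJN} proved this assuming that the critical two-point function on $\Z^d$ is of order $|x|^{2-d}$. Duminil-Copin \& Panis~\cite{DCP} verified the assumption for $d\geq5$.
\end{itemize}
Facts (F4) and (F5) are needed only for the lower bound on $\trel$.

By (F3) the row sums of $S$ are at most $C\min\{L^2,(\beta_c-\beta)^{-1}\}$. We can therefore fix $C_*=C_*(d)$ such that
\begin{equation}\label{eq:chi}
\chi:=C_*\,\Xi_L(\beta)\qquad\text{satisfies}\qquad 1\leq\max_{x}\sum_yS(x,y)\leq\chi\leq C_*L^2 .
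\end{equation}
By (F1) and $\beta\leq(1+\beta)\tanh\beta$ we also have
\begin{equation}\label{eq:C0}
I+JS\leq C_0S,\qquad\text{where }C_0:=1+2d(1+\beta_c).
\end{equation}
Define
\begin{equation}\label{eq:RT}
R:=\sum_{k\geq0}(2\chi)^{-k}S^k=I+\frac{SR}{2\chi},\qquad T:=C_0SR .
\end{equation}
These matrices are symmetric and nonnegative, and they commute with $S$. The row sums of $R$ are at most $2$, and those of $T$ are at most $2C_0\chi$.

\subsection{Discrete convolutions and Wick squares}

We begin with a bound on the square diagram.

\begin{lem}[Growth of discrete convolutions]\label{lem:convolution}
In the setting of Subsection~\ref{sec:setting} we have $\sum_y\big(S^2(x,y)\big)^2\leq C\chi^{1/2}$ for all $x\in\Lambda$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:convolution}]
For $d>4$ the convolution of $(1+|x|)^{2-d}$ with itself is at most $C(1+|x|)^{4-d}$; this is Lemma~7 in~\cite{EJS} with both exponents equal to $(d-2)/2$. Hence (F3) gives $S^2(x,y)\leq C(1+|x-y|)^{4-d}$. Moreover $\sum_yS^2(x,y)\leq\chi^2$. We split the sum at $|x-y|=\chi^{1/2}$ and use $d\geq7$ to obtain
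\[
\sum_y\big(S^2(x,y)\big)^2\leq C\sum_{1\leq j\leq1+\chi^{1/2}}j^{7-d}+C\chi^{(4-d)/2}\chi^2\leq C\chi^{1/2}. \qedhere
\]
\end{proof}

The tree diagrams of the next subsection are the chaos kernels of a Wick square. The following lemma estimates their size.

\begin{lem}[Second moment of Wick squares]\label{lem:wick}
In the setting of Subsection~\ref{sec:setting} let $\Psi$ be a centered Gaussian vector with covariance $T^2$, and let $:\!\Psi_w^2\!:\;=\Psi_w^2-\E[\Psi_w^2]$. Then for all $u\in\R^\Lambda$
\begin{equation}\label{eq:wick}
\Big\|\sum_wu_w\,Te_w\otimes Te_w\Big\|_2^2=\frac12\,\E\Big[\Big(\sum_wu_w:\!\Psi_w^2\!:\Big)^2\Big]\leq C\chi^{1/2}|u|^2 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
The first two expressions both equal $\sum_{w,w'}u_wu_{w'}\big(T^2(w,w')\big)^2$, the second one by Wick's formula. The row sums of the matrix in this quadratic form are
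\[
|T^2e_w|^2=C_0^4\,|R^2S^2e_w|^2\leq16\,C_0^4\,|S^2e_w|^2 .
\]
Lemma~\ref{lem:convolution} now yields \eqref{eq:wick}.
\end{proof}

\subsection{Tree bounds in complex external fields}

The next proposition is the basic equilibrium estimate. No condition is imposed on the real part of the field. One leg of the tree is the actual covariance $A_h$ and not its upper bound $S$, which will matter when we condition on the magnetization.

\begin{prop}[Tree bounds]\label{prop:tree}
In the setting of Subsection~\ref{sec:setting} let $\theta_1:=(12C_0^2\chi^2)^{-1}$. For all $D\subset\Lambda$, $h\in\R^\Lambda$ and $|\theta|\leq\theta_1$ we have $Z^D(h+\ii\theta\one)\neq0$, and for all $x,y,z\in\Lambda$
\begin{align}
|A^D_{h,\theta}(x,y)|&\leq(A^D_hR)(x,y),\label{eq:treeA}\\
|U^D_{h,\theta}(x,y,z)|&\leq4\sum_{w\in\Lambda}(A^D_hR)(x,w)\,T(w,y)\,T(w,z).\label{eq:treeU}
\end{align}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
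We use induction on $|D|$, simultaneously for all $h$ and $\theta$. The case $D=\emptyset$ is trivial, and so are \eqref{eq:treeA} and \eqref{eq:treeU} for $x\notin D$. Let $x\in D$, $D'=D\setminus\{x\}$ and $J_x=Je_x$. For a family $\phi_g(u)$ indexed by fields and sites we write
\[
\mathcal{J}_g[\phi]:=\frac12\int_{-1}^1\sum_{u\in D'}J_{xu}\,\phi_{g+sJ_x}(u)\,ds .
\]
By the induction hypothesis, the function $H(g):=g_x+\mathcal{J}_g[p^{D'}]$ is holomorphic near every point $g=h+\ii\theta\one$ with $|\theta|\leq\theta_1$. It satisfies $Z^{D'}(g+J_x)=e^{2H(g)-2g_x}Z^{D'}(g-J_x)$. Summation over $\sigma_x$ therefore gives
\begin{equation}\label{eq:cavity}
Z^D(g)=2e^{H(g)-g_x}Z^{D'}(g-J_x)\cosh H(g),
\end{equation}
and $p^D_g(x)=\tanh H(g)$ wherever $\cosh H(g)\neq0$.

Put $H_\theta=H(h+\ii\theta\one)$ and define the vector $b_\theta$ by
\[
b_\theta(y):=\partial_{g_y}H(h+\ii\theta\one)=e_x(y)+\mathcal{J}_{h+\ii\theta\one}\big[A^{D'}(\cdot,y)\big].
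\]
Let $b=b_0$. By (F2) and \eqref{eq:C0} we have $e_x\leq b\leq C_0Se_x$. The induction hypothesis \eqref{eq:treeA} gives $|b_\theta(y)|\leq\hat b(y)$, where, by \eqref{eq:RT},
\begin{equation}\label{eq:bhat}
\hat b:=e_x+R(b-e_x)=Rb-\frac{SRe_x}{2\chi}\leq Rb\leq Te_x .
\end{equation}
Since $\partial_\theta H_\theta=\ii\,\one\cdot b_\theta$, it follows that
\[
|H_\theta-H_0|\leq2C_0\chi\theta_1=\frac{1}{6C_0\chi}=:\varepsilon\leq\frac1{10}.
\]
The number $H_0$ is real, so the addition formulas give $|\cosh H_\theta|\geq(2-e^\varepsilon)\cosh H_0$ and $|\sinh H_\theta|\leq e^\varepsilon\cosh H_0$. Consequently
\begin{equation}\label{eq:cosh}
|\cosh H_\theta|^{-2}\leq(1+3\varepsilon)\cosh^{-2}H_0,\qquad|\tanh H_\theta|\leq2 .
\end{equation}
In particular \eqref{eq:cavity} shows that $Z^D(h+\ii\theta\one)\neq0$.

The factor $1+3\varepsilon$ is absorbed by the negative term in \eqref{eq:bhat}. Indeed, $3\varepsilon\hat b\leq3\varepsilon C_0SRe_x=SRe_x/(2\chi)$, so that $(1+3\varepsilon)\hat b\leq Rb$. Differentiation of $p^D_g(x)=\tanh H(g)$ gives $A^D_{h,\theta}(x,y)=b_\theta(y)\cosh^{-2}H_\theta$. Using this identity at $\theta=0$ we conclude that
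\begin{equation}\label{eq:close}
|\cosh H_\theta|^{-2}\,\hat b(w)\leq(Rb)(w)\cosh^{-2}H_0=(A^D_hR)(x,w)\qquad\text{for all }w\in\Lambda .
\end{equation}
This proves \eqref{eq:treeA}. A second differentiation gives
\[
U^D_{h,\theta}(x,y,z)=\cosh^{-2}H_\theta\,\Big(-2\tanh H_\theta\;b_\theta(y)\,b_\theta(z)+\mathcal{J}_{h+\ii\theta\one}\big[U^{D'}(\cdot,y,z)\big]\Big).
\]
By \eqref{eq:bhat} and \eqref{eq:cosh}, the first term in the bracket has modulus at most $4T(x,y)T(x,z)$. By the induction hypothesis \eqref{eq:treeU}, the second one has modulus at most $4\sum_w\big(R(b-e_x)\big)(w)\,T(w,y)T(w,z)$. These two bounds add up to $4\sum_w\hat b(w)\,T(w,y)T(w,z)$. Together with \eqref{eq:close} this proves \eqref{eq:treeU}.
\end{proof}

For $h\in\R^\Lambda$ let $a=A_h\one$ and $V=\one\cdot a$. Thus $V$ is the variance of $M$ under $\langle\cdot\rangle_h$. Since $0\leq a_x\leq\chi$, we have
\begin{equation}\label{eq:a}
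|a|^2\leq\chi V .
\end{equation}
We record the consequences of Proposition~\ref{prop:tree} that are used below.

\begin{cor}[Dependence on the imaginary field]\label{cor:complex}
In the setting of Subsection~\ref{sec:setting} let $h,v\in\R^\Lambda$ and $|\theta|\leq\theta_1$. Then
\begin{gather}
\|U_{h,\theta}[v]\|_2\leq C\chi^{5/4}|v|,\qquad\sum_{x,y,z}|U_{h,\theta}(x,y,z)|\leq C\chi^2V,\label{eq:c1}\\
\|A_{h,\theta}-A_h\|_2\leq C\chi^{3/4}V^{1/2}|\theta|,\qquad\|A_{h,\theta}-A_h\|\leq C\chi^3|\theta|,\label{eq:c2}\\
|p_{h,\theta}-p_h-\ii\theta a|\leq C\chi^{5/2}V^{1/2}\theta^2 .\label{eq:c3}
\end{gather}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
Let $v^+=(|v_x|)_{x\in\Lambda}$ and $u=RA_hv^+$. By \eqref{eq:treeU}, the moduli of the entries of $U_{h,\theta}[v]$ are bounded by the entries of $4\sum_wu_w\,Te_w\otimes Te_w$. Lemma~\ref{lem:wick} hence gives
\[
\|U_{h,\theta}[v]\|_2\leq C\chi^{1/4}|A_hv^+| .
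\]
This implies the first bound in \eqref{eq:c1}. For $v=\one$ the right-hand side is $C\chi^{1/4}|a|$. Since $\partial_\theta A_{h,\theta}=\ii U_{h,\theta}[\one]$, the first bound in \eqref{eq:c2} follows from \eqref{eq:a}.

Next we sum \eqref{eq:treeU} over one and over two indices:
\[
\sum_z|U_{h,\theta}(x,y,z)|\leq C\chi\,(A_hRT)(x,y),\qquad\sum_{y,z}|U_{h,\theta}(x,y,z)|\leq C\chi^2a_x .
\]
The first estimate and $\|A_hRT\|\leq C\chi^2$ give the second bound in \eqref{eq:c2}. The second estimate gives the second bound in \eqref{eq:c1}. By Taylor's formula and \eqref{eq:a} it also gives \eqref{eq:c3}.
\end{proof}

\subsection{Conditioning on the magnetization}\label{sec:fixed}

Throughout this subsection let $r>0$, let $h\in\R^\Lambda$ satisfy $|h|\leq rN^{1/2}$, and let $m$ be admissible. The function $\mu\mapsto\langle M\rangle_{h+\mu\one}$ increases strictly from $-N$ to $N$. There is hence a unique $\mu\in\R$ such that the field $h'=h+\mu\one$ satisfies $\langle M\rangle_{h'}=m$. Note that $\nu_{\beta,h',m}=\nu_{\beta,h,m}$. We put
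\[
A=A_{h'},\qquad a=A\one,\qquad V=\one\cdot a,\qquad\alpha=V^{-1/2}a .
\]
By \eqref{eq:a} we have $|\alpha|\leq\chi^{1/2}$. The next lemma takes care of the frequencies to which Proposition~\ref{prop:tree} does not apply.

\begin{lem}[Decay of characteristic functions]\label{lem:decay}
In the above setting we have $V\geq cN$. Moreover, for all $E\subset\Lambda$ with $|E|\leq3$ and all $|\theta|\leq\pi/2$, the monomial $\sigma_E=\prod_{x\in E}\sigma_x$ satisfies
\begin{equation}\label{eq:decay}
\big|\langle\sigma_E\,e^{\ii\theta M}\rangle_{h'}\big|\leq Ce^{-cN\theta^2}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Let $\kappa=2r\rho^{-1/2}$ and $G=\{x\colon|h_x|\leq\kappa\}$. By Markov's inequality $|G|\geq(1-\rho/4)N$. Conditioning on all other spins shows that $\langle\sigma_x\rangle_{h'}\geq\tanh(\mu-\kappa-2d\beta_c)$ for $x\in G$. If this lower bound were at least $1-\rho/4$, then we would have
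\[
\langle M\rangle_{h'}\geq\big((1-\rho/4)^2-\rho/4\big)N>(1-\rho)N,
\]
which is impossible. Hence $\mu\leq C$, and by symmetry $|\mu|\leq C$.

One of the two parity classes of $\Z^d$ meets $G$ in a set $G'$ with $|G'|\geq N/4$. Given the spins outside $G'\setminus E$, the spins in $G'\setminus E$ are independent and are subject to fields $k_x$ with $|k_x|\leq C$. The squared modulus of the characteristic function of such a spin is $1-\sin^2\theta/\cosh^2k_x\leq1-c\theta^2$. This proves \eqref{eq:decay}. In the same way $A(x,x)\geq c$ for $x\in G'$. All entries of $A$ are nonnegative, so $V\geq cN$.
\end{proof}

Let $\widehat A$ and $\widehat U$ be the second and third cumulant tensors of $\sigma$ under $\nu_{\beta,h,m}$. We can now prove the main result of this section.

\begin{prop}[Cumulants at fixed magnetization]\label{prop:canonical}
In the above setting assume \eqref{eq:condition} and $L\geq L_0$. Then for all $v\in\R^\Lambda$
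\begin{equation}\label{eq:canonicalbounds}
\big\|\widehat A-(A-\alpha\otimes\alpha)\big\|\leq C\chi L^{-1/2},\qquad\|\widehat A\|\leq C\chi,\qquad\|\widehat U[v]\|_2\leq C\chi^{5/4}|v| .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:canonical}]
We omit $h'$ from the subscripts and put $\delta=\chi^2V^{-1/2}$ and $s=\theta V^{1/2}$. Lemma~\ref{lem:decay}, \eqref{eq:condition} and \eqref{eq:chi} give
\begin{equation}\label{eq:delta}
\delta\leq CL^{-1/2}\leq C\chi^{-1/4}.
\end{equation}

We first study the characteristic function $\phi(\theta)=\langle e^{\ii\theta(M-m)}\rangle_{h'}$. It has no zeros in $[-\theta_1,\theta_1]$. Its logarithm vanishes at $0$ together with its first derivative, and its second derivative at $0$ is $-V$. By \eqref{eq:c1} its third derivative is bounded by $C\chi^2V$. Thus $|\log\phi(\theta)+s^2/2|\leq C\delta|s|^3$. Let $\theta_0=c_0\chi^{-2}$, where the constant $c_0>0$ is so small that $\theta_0\leq\theta_1$ and $Cc_0\leq1/4$. For $|\theta|\leq\theta_0$, that is, for $|s|\leq c_0/\delta$, we obtain
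\[
|\phi(\theta)|\leq e^{-s^2/4},\qquad|\phi(\theta)-e^{-s^2/2}|\leq C\delta|s|^3e^{-s^2/4}.
\]
It follows that $\int_{-\theta_0}^{\theta_0}\phi\,d\theta=V^{-1/2}\big(\sqrt{2\pi}+O(\delta)\big)$. For $L\geq L_0$ we may therefore define the complex average
\[
\Pi[f]:=\int_{-\theta_0}^{\theta_0}f(\theta)\phi(\theta)\,d\theta\Big/\int_{-\theta_0}^{\theta_0}\phi(\theta)\,d\theta .
\]
If $f$ takes values in a normed space and $\|f\|\leq1+s^6$, then $\|\Pi[f]\|\leq C$. In addition,
\begin{equation}\label{eq:moments}
\Pi[s]=O(\delta),\qquad\Pi[s^2]=1+O(\delta),\qquad\Pi[s^3]=O(\delta).
\end{equation}

Next we express the conditional moments through $\Pi$. Since $M-m$ is even,
\[
\nu_{\beta,h,m}[\sigma_E]=\int_{-\pi/2}^{\pi/2}\langle\sigma_E\,e^{\ii\theta(M-m)}\rangle_{h'}\,d\theta\Big/\int_{-\pi/2}^{\pi/2}\phi(\theta)\,d\theta .
\]
For $|\theta|\leq\theta_0$ the integrand in the numerator is $\phi(\theta)\langle\sigma_E\rangle_\theta$. Let $|E|\leq3$. By \eqref{eq:decay} and $N\theta_0^2\geq cL$, the range $|\theta|>\theta_0$ contributes at most $Ce^{-cL}$ to each integral. As $V\leq N^2$, we get
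\[
\big|\nu_{\beta,h,m}[\sigma_E]-\Pi[\langle\sigma_E\rangle_\theta]\big|\leq CNe^{-cL}.
\]
Let $\widetilde A$ and $\widetilde U$ be the second and third cumulants of the complex measure $\Pi[\langle\cdot\rangle_\theta]$. Cumulants are polynomials in the moments. Hence the Euclidean norms of the tensors $\widehat A-\widetilde A$ and $\widehat U-\widetilde U$ are at most $CN^{5/2}e^{-cL}\leq CL^{-1/2}$. It thus suffices to estimate $\widetilde A$ and $\widetilde U$.

Put $q=p_\theta-\Pi[p_\theta]$ and $B=A_\theta-A$. We expand the centered moments and use $\Pi[q]=0$ to obtain
\begin{align}
\widetilde A&=A+\Pi\big[B+q\otimes q\big],\label{eq:totalA}\\
\widetilde U[v]&=\Pi\big[U_\theta[v]+(q\cdot v)B+q\otimes Bv+Bv\otimes q+(q\cdot v)\,q\otimes q\big].\label{eq:totalU}
\end{align}
By \eqref{eq:c2}, \eqref{eq:c3} and \eqref{eq:moments} we have
\[
\|B\|_2\leq C\chi^{3/4}|s|,\qquad\|B\|\leq C\chi\delta|s|,\qquad|q-\ii s\alpha|\leq C\chi^{1/2}\delta(1+s^2).
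\]
Recall that $|\alpha|\leq\chi^{1/2}$. Then \eqref{eq:totalA} and \eqref{eq:moments} give
\[
\widetilde A=A-\Pi[s^2]\,\alpha\otimes\alpha+O(\chi\delta)=A-\alpha\otimes\alpha+O(\chi\delta)
\]
in operator norm. This proves the first two bounds in \eqref{eq:canonicalbounds}.

We finally estimate the five terms of \eqref{eq:totalU} in Hilbert--Schmidt norm. The first one is $O(\chi^{5/4}|v|)$ by \eqref{eq:c1}. The second one is $O(\chi^{1/2}\chi^{3/4}|v|)$. The third and fourth ones are $O(\chi^{3/2}\delta|v|)$. The fifth one equals
\[
-\ii\,\Pi[s^3]\,(\alpha\cdot v)\,\alpha\otimes\alpha+O(\chi^{3/2}\delta|v|),
\]
which is $O(\chi^{3/2}\delta|v|)$ by \eqref{eq:moments}. Since $\chi^{3/2}\delta\leq C\chi^{5/4}$ by \eqref{eq:delta}, the last bound in \eqref{eq:canonicalbounds} follows.
\end{proof}

\subsection{Summary}\label{sec:summary}

The table collects the bounds of Proposition~\ref{prop:tree}, Corollary~\ref{cor:complex} and Proposition~\ref{prop:canonical}, with constant factors omitted.

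\begin{center}
\begin{tabular}{||l|l|c|c||}
\hline\hline
Ensemble & Assumptions & $\|A\|$ & $\|U[v]\|_2/|v|$\\
\hline\hline
unconstrained & $h\in\R^\Lambda$, $|\theta|\leq\theta_1$ & $\Xi$ & $\Xi^{5/4}$\\
\hline
fixed magnetization & $|h|\leq rN^{1/2}$, $m$ admissible, \eqref{eq:condition} & $\Xi$ & $\Xi^{5/4}$\\
\hline\hline
\end{tabular}
\end{center}

The exponent that scaling alone would suggest in the last column is $3/2$. What the next section needs is that the actual exponent is smaller.

\section{Kawasaki dynamics}\label{sec:dynamics}

\subsection{Variance estimates along stochastic localization}\label{sec:localization}

In this subsection let $d\geq7$, $\beta\in[0,\beta_c]$ and $L\geq L_0$, assume \eqref{eq:condition}, let $m$ be admissible, and let $\nu=\nu_{\beta,\eta,m}$ be the measure in \eqref{eq:trel}. The matrix $K=Q+(2d+1)I$ is positive definite and $\|K\|\leq4d+1$. Let $\sigma$ have law $\nu$, and let $B$ be an independent standard Brownian motion in $\R^\Lambda$. For $t\in[0,\beta]$ define
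\begin{equation}\label{eq:observation}
Y_t=tK^{1/2}\sigma+B_t,\qquad h_t=\eta+K^{1/2}Y_t .
\end{equation}
Let $(\mathcal F_t)$ be the augmented filtration of $Y$, and let $\nu_t$ be the conditional law of $\sigma$ given $\mathcal F_t$. By Bayes' formula, $\nu_t(\sigma)$ is proportional to $\nu(\sigma)\exp(\sigma\cdot K^{1/2}Y_t-\frac t2\,\sigma\cdot K\sigma)$. Since $\sigma_x^2=1$, this means that
\[
\nu_t=\nu_{\beta-t,\,h_t,\,m}.
\]
We write $\widehat A_t$ and $\widehat U_t$ for its second and third cumulants. The innovation process $W_t=Y_t-\int_0^tK^{1/2}\nu_s[\sigma]\,ds$ is an $(\mathcal F_t)$-Brownian motion. For a function $F$ of the spins put $w_t=\Cov_{\nu_t}(F,\sigma)\in\R^\Lambda$. It\^o's formula gives the standard equations of stochastic localization (see, e.g., \cite{EKZ,CE}):
\begin{gather}
d\nu_t[F]=w_t\cdot K^{1/2}dW_t,\qquad dw_t=-\widehat A_tKw_t\,dt+\text{martingale increment},\label{eq:dw}\\
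d\widehat A_t=-\widehat A_tK\widehat A_t\,dt+\widehat U_t[K^{1/2}dW_t].\label{eq:dA}
\end{gather}
As $\Lambda$ is finite, all integrands below are bounded and all local martingales are martingales.

Proposition~\ref{prop:canonical} requires a bound on the field, so we stop the process. Let
\[
r=(6d+1)\beta_c+\big(8(4d+1)\beta_c\big)^{1/2},\qquad\zeta=\beta\wedge\inf\{t\colon|h_t|\geq rN^{1/2}\}.
\]
By \eqref{eq:observation}, the event $\{\zeta<\beta\}$ is contained in $\{\sup_{t\leq\beta_c}|B_t|^2\geq8\beta_cN\}$. The latter event is independent of $\sigma$. By Doob's inequality for $\exp(|B_t|^2/(4\beta_c))$, its probability is at most $2^{N/2}e^{-2N}\leq e^{-N}$. Therefore
\begin{equation}\label{eq:bad}
\E\big[1_{\{\zeta<\beta\}}\,\nu_\zeta[F^2]\big]=\E\big[1_{\{\zeta<\beta\}}F(\sigma)^2\big]\leq e^{-N}\nu[F^2].
\end{equation}
Put $\tau_t=1/\Xi_L(\beta-t)=\beta_c-\beta+t+L^{-2}\leq\beta_c+1$. Condition \eqref{eq:condition} also holds at the inverse temperature $\beta-t$. Proposition~\ref{prop:canonical} hence gives, for $t\leq\zeta$ and $v\in\R^\Lambda$,
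\begin{equation}\label{eq:inputs}
\|\widehat A_t\|\leq C\tau_t^{-1},\qquad\|\widehat U_t[v]\|_2^2\leq C\tau_t^{-5/2}|v|^2 .
\end{equation}

Consider the linear equation $\dot v_t=K\widehat A_tv_t$. The first bound in \eqref{eq:inputs} by itself allows $|v_t|$ to grow like $(\tau_t/\tau_s)^C$ with an uncontrolled exponent. The next lemma shows that in mean square the exponent is one. This is where the Wick square is integrated in time.

\begin{lem}[Second moment of the linearized flow]\label{lem:flow}
In the above setting let $s\in[0,\beta]$, and let $v_s$ be a bounded $\mathcal F_s$-measurable vector that vanishes on $\{\zeta\leq s\}$. Let $(v_t)_{t\in[s,\beta]}$ solve $\dot v_t=K\widehat A_tv_t$. Then
\[
\E\big[|v_{\zeta\vee s}|^2\big]\leq C\tau_s^{-2}\,\E\big[|v_s|^2\big].
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $y_t=\widehat A_tv_t$. By \eqref{eq:dA} the two drift terms of $y$ cancel. Using the symmetry of $\widehat U_t$ we get
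\[
dy_t=\widehat U_t[v_t]K^{1/2}dW_t,\qquad\dot v_t=Ky_t .
\]
Put $\zeta'=\zeta\vee s$, $f(t)=\E[|v_{t\wedge\zeta'}|^2]$ and $g(t)=\E[|y_{t\wedge\zeta'}|^2]$. The function $g$ is nondecreasing, and $g(s)\leq C\tau_s^{-2}f(s)$ by \eqref{eq:inputs}. Minkowski's inequality and $t-s\leq\tau_t$ give
\begin{equation}\label{eq:fg}
f(t)\leq2f(s)+C\tau_t^2\,g(t).
\end{equation}
It\^o's isometry, \eqref{eq:inputs} and \eqref{eq:fg} imply
\[
g(t)\leq g(s)+C\int_s^t\tau_u^{-5/2}f(u)\,du\leq C\tau_s^{-2}f(s)+C\int_s^t\tau_u^{-1/2}g(u)\,du .
\]
The integral $\int_0^\beta\tau_u^{-1/2}du$ is at most $2(\beta_c+1)^{1/2}$, uniformly in $\beta$ and $L$. Gronwall's lemma therefore gives $g(\beta)\leq C\tau_s^{-2}f(s)$. Inserting this into \eqref{eq:fg} proves the claim.
\end{proof}

By duality, Lemma~\ref{lem:flow} compares the variance under $\nu$ with the variance at infinite temperature.

\begin{prop}[Conservation of variance]\label{prop:variance}
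In the above setting every function $F$ satisfies
\[
\Var_\nu(F)\leq C\,\Xi_L(\beta)\,\E\big[\Var_{\nu_\beta}(F)\big].
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:variance}]
We may assume that $\nu[F]=0$. The first equation in \eqref{eq:dw} gives
\begin{equation}\label{eq:decomposition}
\Var_\nu(F)=\E\big[\Var_{\nu_\zeta}(F)\big]+\int_0^\beta\E\big[1_{\{s<\zeta\}}\,w_s\cdot Kw_s\big]\,ds .
\end{equation}
Fix $s$, and let $v$ be the process in Lemma~\ref{lem:flow} with $v_s=1_{\{s<\zeta\}}w_s$. By \eqref{eq:dw}, the process $w_t\cdot v_t$ is a martingale on $[s,\beta]$. Optional stopping, the Cauchy--Schwarz inequality and Lemma~\ref{lem:flow} yield
\[
\E\big[|v_s|^2\big]=\E\big[w_\zeta\cdot v_{\zeta\vee s}\big]\leq C\tau_s^{-1}\,\E\big[|w_\zeta|^2\big]^{1/2}\,\E\big[|v_s|^2\big]^{1/2}.
\]
Thus $\E[1_{\{s<\zeta\}}|w_s|^2]\leq C\tau_s^{-2}\,\E[|w_\zeta|^2]$. Since $\int_0^\beta\tau_s^{-2}ds\leq\Xi$, the integral in \eqref{eq:decomposition} is at most $C\,\Xi\,\E[|w_\zeta|^2]$.

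The Cauchy--Schwarz inequality also gives $|w_\zeta|^2\leq\|\widehat A_\zeta\|\Var_{\nu_\zeta}(F)$. On $\{\zeta=\beta\}$ we have $\|\widehat A_\zeta\|\leq C$ by \eqref{eq:inputs}. On $\{\zeta<\beta\}$ we use the trivial bound $\|\widehat A_\zeta\|\leq N$ and \eqref{eq:bad}. Since $\Xi\geq c$, we arrive at
\[
\Var_\nu(F)\leq C\,\Xi\,\Big(\E\big[\Var_{\nu_\beta}(F)\big]+Ne^{-N}\Var_\nu(F)\Big).
\]
As $\Xi\leq L^2$, the last term can be absorbed into the left-hand side if $L_0$ is large enough.
\end{proof}

The measure $\nu_\beta$ is a product measure conditioned on its sum. For such measures we use Theorem~1.1 of Anari, Liu, Oveis Gharan \& Vinzant~\cite{ALOV} in the following special case. Let $\lambda\in(0,\infty)^\Lambda$, and give each $n$-element set $P\subset\Lambda$ a probability proportional to $\prod_{x\in P}\lambda_x$. The generating polynomial of this measure is strongly log-concave. Consider the Markov chain that deletes a uniformly chosen element of $P$ and then inserts an element $y$, chosen outside the remaining set with probability proportional to $\lambda_y$. The theorem states that this reversible chain has spectral gap at least $1/n$.

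\begin{lem}[Variance at infinite temperature]\label{lem:terminal}
In the above setting every function $F$ satisfies
\[
\E\big[\Var_{\nu_\beta}(F)\big]\leq\frac CN\sum_{x,y\in\Lambda}\nu\big[(\nabla_{xy}F)^2\big].
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:terminal}]
Let $P=\{x\colon\sigma_x=1\}$, $n=(N+m)/2$ and $\lambda_x=e^{2h_\beta(x)}$. The quoted result gives
\[
\Var_{\nu_\beta}(F)\leq\frac12\,\nu_\beta\Big[\sum_{x\in P}\sum_{y\notin P}\frac{\lambda_y}{\lambda_x+\sum_{z\notin P}\lambda_z}\,(\nabla_{xy}F)^2\Big].
\]
We take expectations. Since $\nu_\beta$ is the conditional law of $\sigma$ given $\mathcal F_\beta$, the right-hand side becomes an expectation over the pair $(\sigma,h_\beta)$. Given $\sigma$, each $h_\beta(x)$ is Gaussian with mean and variance bounded by $C$. The inequality between the harmonic and the arithmetic mean therefore shows that
\[
\E\Big[\frac{\lambda_y}{\sum_{z\notin P}\lambda_z}\,\Big|\,\sigma\Big]\leq\frac1{(N-n)^2}\sum_{z\notin P}\E\big[\lambda_y\lambda_z^{-1}\,\big|\,\sigma\big]\leq\frac C{N-n}.
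\]
Since $N-n\geq\rho N/2$, the claim follows.
\end{proof}

\subsection{Upper bound on the relaxation time}\label{sec:upper}

It remains to replace arbitrary exchanges by exchanges of neighbours. The next lemma is known (see Spohn \& Yau~\cite{SY} and, for inhomogeneous product measures, Quastel~\cite{Quastel}). We include a proof to make clear that it needs no mixing assumption.

\begin{lem}[Moving particles]\label{lem:moving}
Let $\beta\in[0,\beta_c]$ and let $\nu$ be the measure in \eqref{eq:trel}. Then every function $F$ satisfies
\[
\frac1N\sum_{x,y\in\Lambda}\nu\big[(\nabla_{xy}F)^2\big]\leq CL^2\,\mathcal E(F).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:moving}]
Consider first a measure for which every permutation of three spins changes the probability of a configuration by a factor of at most $C$. Let $\ell(i,j)$ be the $L^2$-norm of $\nabla_{ij}F$. The identity $(i\,k)=(i\,j)(j\,k)(i\,j)$ between transpositions gives
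\begin{equation}\label{eq:triangle}
\ell(i,k)\leq C\big(\ell(i,j)+\ell(j,k)\big).
\end{equation}

Now consider independent spins at sites $0,\dots,n$ in fields $k_0,\dots,k_n$ with $|k_i|\leq2d\beta_c$, conditioned on their sum. We claim that if $k_u,\dots,k_v$ take at most $q$ different values, then
\begin{equation}\label{eq:types}
\ell(u,v)\leq C_q\sum_{u\leq i<v}\ell(i,i+1),
\end{equation}
where $C_q$ depends only on $q$ and $d$. Let $u=i_0<\dots<i_J\leq v$ be the sites with field $k_u$. Exchanges among these sites preserve the measure. The transposition $(i_0\,i_J)$ is a product of the transpositions $(i_j\,i_{j+1})$ in which each occurs at most twice. Hence $\ell(u,i_J)\leq2\sum_j\ell(i_j,i_{j+1})$. For $q=1$ this is \eqref{eq:types}. For $q>1$, the interior of each of the intervals $[i_j,i_{j+1}]$ and $[i_J,v]$ carries at most $q-1$ values. The induction hypothesis and two applications of \eqref{eq:triangle} therefore give a bound of the form \eqref{eq:types} for each of these intervals. One more application of \eqref{eq:triangle}, to the sites $u$, $i_J$ and $v$, proves the claim.

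For $x,y\in\Lambda$ let $\gamma_{xy}=(x_0,x_1,\dots)$ be the shortest path from $x$ to $y$ that adjusts the coordinates in their natural order. It has at most $dL$ edges, and the sites $x_0,x_2,x_4,\dots$ are pairwise nonadjacent. Condition $\nu$ on the spins at all other sites. The resulting measure is of the type just considered, with fields in $\beta\{-2d,\dots,2d\}$. We apply \eqref{eq:types} with $q=4d+1$, square, use the Cauchy--Schwarz inequality, and average over the conditioning. We then apply \eqref{eq:triangle} under $\nu$ to the exchanges of $x_{2j}$ and $x_{2j+2}$, and to the last edge if the path has odd length. The result is
\[
\nu\big[(\nabla_{xy}F)^2\big]\leq CL\sum_{\{u,u'\}\in\gamma_{xy}}\nu\big[(\nabla_{uu'}F)^2\big].
\]
Each edge belongs to at most $2L^{d+1}$ of the paths. Summation over $x$ and $y$ proves the lemma.
\end{proof}

We are ready to state the first main result.

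\begin{thm}[Upper bound on the relaxation time]\label{thm:upper}
Let $d\geq7$ and $\rho\in(0,1)$. There is a constant $C$, depending only on $d$ and $\rho$, with the following property. Let $L\geq2$ and $\beta\in[0,\beta_c]$, and if $d\in\{7,8\}$ assume \eqref{eq:condition}. Then for every boundary condition $\omega\in\{-1,0,1\}^{\Z^d\setminus\Lambda}$ and every integer $m$ with $m-L^d$ even and $|m|\leq(1-\rho)L^d$,
\[
\trel\leq\frac{C\,L^2}{\beta_c-\beta+L^{-2}} .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $d\geq9$, then \eqref{eq:condition} holds because $\Xi^4\leq L^8$. For $L\geq L_0$ we combine Proposition~\ref{prop:variance}, Lemma~\ref{lem:terminal} and Lemma~\ref{lem:moving} to obtain $\Var_\nu(F)\leq C\,\Xi\,L^2\,\mathcal E(F)$. For $L<L_0$, all configurations with magnetization $m$ have probability at least $c$, and they are connected by exchanges of neighbours. Hence $\trel\leq C$ in this case, while $L^2\,\Xi\geq c$.
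\end{proof}

\subsection{The dynamical critical exponent}\label{sec:sharp}

For the lower bound we insert linear functions of the spins into \eqref{eq:trel}. The idea is classical. What has to be checked is that the conditioning does not destroy their variance. Let $\bar\chi_\ell(\beta)$ be the largest row sum of the zero-field two-point function in the box $\{1,\dots,\ell\}^d$.

\begin{lem}[Susceptibility in a box]\label{lem:susceptibility}
For $d\geq7$, $\ell\geq1$ and $\beta\in[0,\beta_c]$ we have $\bar\chi_\ell(\beta)\geq c\,\Xi_\ell(\beta)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:susceptibility}]
By (F4), the $\beta$-derivative of each row sum is at most $2d\,\bar\chi_\ell^2$. The Lipschitz function $\bar\chi_\ell$ therefore satisfies $-\partial_\beta(1/\bar\chi_\ell)\leq2d$ almost everywhere. With (F5) we get
\[
\frac1{\bar\chi_\ell(\beta)}\leq\frac1{\bar\chi_\ell(\beta_c)}+2d(\beta_c-\beta)\leq C\big(\ell^{-2}+\beta_c-\beta\big). \qedhere
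\]
\end{proof}

\begin{thm}[Sharp order of the relaxation time]\label{thm:sharp}
Let $d\geq7$. There are constants $c,C>0$, depending only on $d$, with the following property. Let $L\geq2$ be even and $\beta\in[0,\beta_c]$, and if $d\in\{7,8\}$ assume \eqref{eq:condition}. Then Kawasaki dynamics in $\{1,\dots,L\}^d$ with free boundary condition and zero magnetization satisfies
\[
\frac{c\,L^2}{\beta_c-\beta+L^{-2}}\leq\trel\leq\frac{C\,L^2}{\beta_c-\beta+L^{-2}} .
\]
In particular, $cL^4\leq\trel\leq CL^4$ for $d\geq9$ and $\beta=\beta_c$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound is Theorem~\ref{thm:upper} with $\rho=1/2$. For the lower bound we may assume that $L$ is large, because $\trel\geq c$ for bounded $L$. We apply Proposition~\ref{prop:canonical} with $h=0$ and $m=0$. By symmetry $\mu=0$, so that $A=S$.

Let $\varepsilon\in(0,1/10)$ and $\ell=\lfloor\varepsilon L\rfloor\geq1$. The constants below do not depend on $\varepsilon$. The box $\Lambda$ contains $k\geq c\varepsilon^{-d}$ disjoint cubes of side length $5\ell$. For the $j$-th cube let $D_j'\subset D_j$ be the concentric cubes of side lengths $\ell$ and $3\ell$, and define
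\[
g_j(x)=\max\big\{0,\,1-\operatorname{dist}_\infty(x,D_j)/\ell\big\}.
\]
The functions $g_j$ have disjoint supports, and they satisfy
\begin{equation}\label{eq:test}
|g_j|^2\leq(5\ell)^d,\qquad\mathcal E(g_j\cdot\sigma)\leq C\ell^{d-2}.
\end{equation}

For $x\in D_j'$, translate the box $\{1,\dots,\ell\}^d$ so that the site with the largest row sum is moved to $x$. The translated box lies in $D_j$. Hence (F1) gives $\sum_{y\in D_j}S(x,y)\geq\bar\chi_\ell(\beta)$. Lemma~\ref{lem:susceptibility} and $\Xi_\ell\geq c\varepsilon^2\,\Xi_L$ then imply
\[
g_j\cdot Sg_j\geq\ell^d\,\bar\chi_\ell(\beta)\geq c\,\varepsilon^2\ell^d\chi .
\]
On the other hand, the disjointness of the supports gives
\[
\sum_{j=1}^k(\alpha\cdot g_j)^2\leq(5\ell)^d|\alpha|^2\leq(5\ell)^d\chi .
\]
We can thus choose $j$ such that $(\alpha\cdot g_j)^2\leq C\varepsilon^d\ell^d\chi$. For this $j$, the first bound in \eqref{eq:canonicalbounds} yields
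\[
\Var_\nu(g_j\cdot\sigma)=g_j\cdot\widehat Ag_j\geq\big(c\,\varepsilon^2-C\varepsilon^d-CL^{-1/2}\big)\,\ell^d\chi .
\]
Fix $\varepsilon$, depending only on $d$, so small that $C\varepsilon^d\leq c\varepsilon^2/4$. For large $L$ the bracket is then at least $c\varepsilon^2/2$. Together with \eqref{eq:test} this shows that $\trel$ is at least a positive constant times $L^2\chi$, which is the asserted lower bound.
\end{proof}

\end{document}
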